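\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\UU}{\mathbb U}
\newcommand{\VV}{\mathbb V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\mathfrak d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ul}{\underline}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{The KP-II Limit of the Euler--Poisson System\\ for Large Data and All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

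\begin{abstract}
We justify the KP-II limit of the two-dimensional Euler--Poisson system for ions on the whole time axis $t\ge0$, at every ion temperature $T_i\ge0$. The data are irrotational long waves with Schwartz profiles of any size. They need not be well prepared or satisfy a zero-mass condition. When the amplitude $\e$ is small, the solution is global and smooth. It is approximated in every Sobolev norm, uniformly in time, by two counter-propagating KP-II waves with a corrected linear phase. Without this correction, the approximation holds exactly for times $o(\e^{-5/2})$.
\end{abstract}

\section{Introduction}

Ion-acoustic waves in the plane are governed by the Euler--Poisson system
\begin{equation}\label{EP}
\begin{cases}
\partial_tn+\nabla\cdot(n\bu)=0,\\
\partial_t\bu+\bu\cdot\nabla\bu+T_i\nabla n/n=-\nabla\phi,\\
\Delta\phi=e^\phi-n,
\end{cases}
\end{equation}
for the ion density $n$, the ion velocity $\bu$ and the potential $\phi$. The constant $T_i\ge0$ is the ion temperature. Formally, waves of amplitude $\e$, length $\e^{-1/2}$ and width $\e^{-1}$ obey the Kadomtsev--Petviashvili II (KP-II) equation in the slow time $s=\e^{3/2}t$.

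Pu \cite[Theorem 2.1]{Pu} proved this for $T_i>0$. His data describe a single wave, prepared to third order in $\e$, and the slow time is restricted to a bounded interval fixed before $\e$. Liu and Pu \cite{LP} treated $T_i=0$, also on bounded intervals of slow time. For the related KdV and Zakharov--Kuznetsov limits, see \cite{GPu,Pu,LLS,HK}. KP approximations usually require zero-mass conditions as well, since the equation contains $\partial_1^{-1}$; see the discussion in \cite{AL}. Global smooth irrotational solutions with small data were constructed in $\R^3$ by Guo and Pausader \cite{GPa}. We refer to \cite{EJW} for cold ions in $\R^3$ and for references to recent small data results in $\R^2$. Long waves in the KP regime are not a small perturbation of linear waves: their norm in the critical space $\dot H^{-1/2}$ is of order one, and it diverges as $\e\to0$ if the zero-mass condition fails.

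In this paper we remove the restriction on time, the preparation of the data and the zero-mass condition, for irrotational flows and all $T_i\ge0$. We use two results on KP-II with large data: Chen's scattering theorem in $L^2$ \cite{Ch}, and the theory of the Miura map of Kenig and Martel \cite{KM}. Scattering in $L^2$ does not control the critical norm at low frequencies. We show that the Miura map, applied in all Galilean frames, prevents these frequencies from concentrating in narrow sectors, and that they then interact weakly.

Several other tools are borrowed. The function spaces and the low frequency trilinear estimate follow Hadac, Herr and Koch \cite{HHK}. The nonresonance of ion waves and the inflection point of their dispersion relation appear in \cite{GPa}. Angular regularity is used to improve Strichartz estimates as in \cite{Tao,St,GW}. The energy is corrected by a normal form, following \cite{Sh,HITW}.

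Section 2 derives the KP-II equations and states Theorem \ref{main}. Section 3 gives estimates for \eqref{EP} that do not depend on the length of the time interval, and Section 4 proves the theorem. The linear estimates are proved in Appendix A and the low frequency bound for KP-II in Appendix B.

We write $\|\cdot\|$ for the $L^2(\R^2)$ norm, $L^pL^q$ for $L^p_tL^q_x$, and
\[
D=-i\nabla,\qquad \Omega=x_1\partial_2-x_2\partial_1,\qquad \|f\|_*=\||D|^{-1/2}f\|,\qquad \ul r=\min(r,1).
\]
The symbol $f^\pm$ stands for $f$ or $\bar f$. For $\lambda\in2^{\mathbb Z}$, $f_\lambda=P_\lambda f$ is a radial Littlewood--Paley piece with frequencies in $[\lambda/2,2\lambda]$. The enlarged cutoff $\widetilde P_\lambda$ has frequencies in $[\lambda/4,4\lambda]$. Constants may depend on $T_i$. When a frequency $\nu$ is given, $A\lessapprox B$ means $A\lesssim\jb\nu^CB$ with an absolute exponent $C$.

\section{Formal derivation and the main results}

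\subsection{Dispersive form of the system}
Put
\[
K=(1-\Delta)^{-1},\qquad q=(T_i+K)^{1/2},\qquad \Lambda=|D|q,\qquad \cL=\partial_t+i\Lambda,\qquad V=\sqrt{1+T_i}.
\]
We use the same letters for multipliers and their symbols. Let $\rho=n-1$ be small in $L^\infty$. The operator $K$ has norm at most one on every $L^p$. Iteration of $\phi=K\rho-K(e^\phi-1-\phi)$ therefore gives a convergent series
\begin{equation}\label{series}
\phi=\sum_{m\ge1}\phi_m(K\rho,\dots,K\rho),\qquad
\|\phi_m(f_1,\dots,f_m)\|_{L^p}\le C^m\prod_j\|f_j\|_{L^{p_j}},\quad \frac1p=\sum_j\frac1{p_j}.
\end{equation}
The multilinear operators $\phi_m$ commute with translations and rotations, so the Leibniz rule applies to them. For irrotational $\bu$ define
\[
W=q\rho-i|D|^{-1}\nabla\cdot\bu,\qquad\text{so that}\qquad \rho=q^{-1}\operatorname{Re}W,\quad \bu=\nabla|D|^{-1}\operatorname{Im}W.
\]
Then \eqref{EP} becomes
\begin{equation}\label{W}
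\begin{gathered}
\cL W=\cB(W,W)-i|D|h(\rho),\\
\cB(W,W)=-q\nabla\cdot(\rho\bu)-\tfrac i2|D|\big(|\bu|^2-T_i\rho^2-K[(K\rho)^2]\big).
\end{gathered}
\end{equation}
Here $\cB$ is symmetric and real bilinear, and $h$ collects the terms of degree at least three in $T_i\log(1+\rho)+\phi$.

We use the standard local theory, see \cite{LLS}. Data with $(\rho,\bu)\in H^\infty$ and $\inf n>0$ give a unique $H^\infty$ solution, which continues as long as $\|(\rho,\bu)\|_{H^4}$ and $\sup 1/n$ stay bounded. Irrotationality persists. So does the property $\Omega W\in H^\infty$, because $\Omega W$ solves the linearized equation.

\subsection{Formal derivation of the KP-II equations}
Introduce
\[
\Sigma f(x)=\e f(y),\qquad y=(\e^{1/2}x_1,\e x_2),\qquad s=\e^{3/2}t,
\]
and write $(\rho,\bu,\phi,W)(t)=\Sigma(\mathsf n,\mathsf u,\Phi,\mathsf W)(s)$. For frequencies dual to $y$, let
\[
|\xi|_\e=(\xi_1^2+\e\xi_2^2)^{1/2},\qquad
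\Lambda_\e=\e^{-3/2}\Lambda(\e^{1/2}|\xi|_\e),\qquad
\omega_\e=\sgn(\xi_1)\Lambda_\e-V\xi_1/\e.
\]
Note that $\|\Sigma f\|=\e^{1/4}\|f\|$ and $\|\Sigma f\|_*=\||D|_\e^{-1/2}f\|$. Since $\Lambda(r)=Vr-r^3/(2V)+c_5r^5+O(r^7)$, we have locally uniformly in $\xi_1\neq0$
\begin{equation}\label{omega}
\omega_\e=\omega+\e\omega^{(1)}+O(\e^2),\qquad
\omega=\frac{V\xi_2^2}{2\xi_1}-\frac{\xi_1^3}{2V},\qquad
\omega^{(1)}=-\frac{V\xi_2^4}{8\xi_1^3}-\frac{3\xi_1\xi_2^2}{4V}+c_5\xi_1^5.
\end{equation}
Let $\Pi_\pm$ be the projections onto $\pm\xi_1>0$, and define real functions $p_\pm$ by $\mathsf W=2V(\Pi_+p_++\Pi_-p_-)$. Replacing $q$ by $V$, $K$ by $1$ and $|\xi|_\e$ by $|\xi_1|$, we find formally
\begin{gather}
\mathsf n=p_++p_-+o(1),\qquad \mathsf u=V(p_+-p_-)\mathbf e_1+o(1),\label{nu}\\
\partial_sp_\pm\pm\Big(\frac V\e\partial_1+i\omega_\e\Big)p_\pm=-\frac V2\partial_1\big(p_+^2-p_-^2\mp2p_+p_-\big)+o(1).\label{p}
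\end{gather}
The two waves separate with speed $2V/\e$. Dropping their coupling gives, in the moving frames, the KP-II equations
\begin{equation}\label{KP}
\partial_sa_\pm\pm\Big(Va_\pm\partial_1a_\pm+\frac1{2V}\partial_1^3a_\pm+\frac V2\partial_1^{-1}\partial_2^2a_\pm\Big)=0,
\end{equation}
which are understood in Duhamel form.

\begin{proposition}[Bourgain \cite{Bo}, Chen {\cite[Theorem 1.1]{Ch}}]\label{chen}
For real Schwartz data, \eqref{KP} has a global solution in $C(\R;H^\infty)$ with constant $L^2$ norm. The profile $f_\pm(s)=e^{\pm is\omega}a_\pm(s)$ converges in $L^2$ as $s\to\infty$.
\end{proposition}

The following bound is proved in Appendix B.

\begin{lemma}\label{miura}
These solutions satisfy, with $C$ depending on the data,
\[
\int\frac{|\widehat{a_\pm}(s,\xi)|^2}{\xi_1^2+(\xi_2/\xi_1-p)^2}\,d\xi\le\frac C{\jb p}\qquad\text{for all }s,p\in\R.
\]
\end{lemma}

\subsection{Main results}
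The KP-II waves with corrected phase are
\[
a_\pm^\e(s)=e^{\mp is(\omega_\e-\omega)}a_\pm(s).
\]
For a pair $b=(b_+,b_-)$, put $\widetilde b_\pm(s,y)=b_\pm(s,y_1\mp Vs/\e,y_2)$ and
\[
\mathrm{Err}_m(s;b)=\|\mathsf n-\widetilde b_+-\widetilde b_-\|_{H^m}+\|\Phi-\widetilde b_+-\widetilde b_-\|_{H^m}+\|\mathsf u-V(\widetilde b_+-\widetilde b_-)\mathbf e_1\|_{H^m}.
\]
The norms are taken in $y$, at the slow time $s$.

\begin{theorem}\label{main}
Let $T_i\ge0$. Let $(r^\e,\mathbf w^\e)\to(r,\mathbf w)$ in $\mathcal S(\R^2;\R\times\R^2)$ as $\e\to0$, and consider \eqref{EP} with
\begin{equation}\label{data}
n(0)=1+\Sigma r^\e,\qquad \bu(0)=\nabla\Delta^{-1}\nabla\cdot\Sigma\mathbf w^\e.
\end{equation}
Let $a_\pm$ solve \eqref{KP} with $a_\pm(0)=\frac12(r\pm w_1/V)$.

1) There is $\e_0>0$ such that, for $0<\e<\e_0$, the smooth solution exists for all $t\ge0$. Moreover, $e^{it\Lambda}W(t)$ converges in $L^2$ as $t\to\infty$.

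2) For every $m\ge0$,
\[
\lim_{\e\to0}\ \sup_{s\ge0}\ \mathrm{Err}_m(s;a^\e)=0.
\]

3) Suppose $(r,w_1)\ne0$, and let $m\ge0$ and $S_\e>0$. Then
\[
\lim_{\e\to0}\ \sup_{0\le s\le S_\e}\mathrm{Err}_m(s;a)=0\qquad\text{if and only if}\qquad \e S_\e\to0.
\]
\end{theorem}

\begin{remark}
If $\Sigma\mathbf w^\e$ is irrotational, the projection in \eqref{data} leaves it unchanged. In general, the projection allows any two real Schwartz functions to occur as $a_\pm(0)$. The choice $w_1=Vr$ gives the single wave of \cite{Pu}. Part 3) extends the time of validity of the usual KP-II approximation from $t=O(\e^{-3/2})$ to the optimal range $t=o(\e^{-5/2})$.
\end{remark}

\begin{remark}
We do not obtain a rate of convergence. For prepared data and bounded $s$, \cite{Pu} gives the rate $O(\e)$ and allows a small rotational remainder. The Zakharov--Kuznetsov limit of \cite{Pu} is not considered here.
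\end{remark}

\section{Uniform estimates}

\subsection{Linear estimates and function spaces}
The next lemma is proved in Appendix A.

\begin{lemma}\label{linear}
(i) If three vectors $\xi^1,\xi^2,\xi^3$ add up to zero, and $\mu,\lambda$ are their smallest and largest lengths, then
\[
|\pm\Lambda(\xi^1)\pm\Lambda(\xi^2)\pm\Lambda(\xi^3)|\gtrsim\mu\jb\mu^{-2}\ul\lambda^2.
\]
In (ii)--(v), $f$ has frequencies in $[\nu/2,2\nu]$ and $L=e^{-it\Lambda}f$.

(ii) If $\nu\le1/4$, then $\|L(t)\|_{L^\infty}\lesssim|t|^{-1}\|f\|_{L^1}$ and $\|L\|_{L^4L^4}+\|L\|_{L^3L^6}\lesssim\|f\|$.

(iii) If $\ell\ge1$ and $f$ contains only angular modes $e^{im\theta}$ with $|m|\le\ell$, then
\[
\|L\|_{L^2L^\infty}\lessapprox\nu^{1/6}\ell^{1/6}\|f\|,\qquad \|L\|_{L^2L^{48}}\lessapprox\nu^{1/8}\ell^{1/4}\|f\|.
\]

(iv) There is $c_0>0$ such that $\|L\,e^{-it\Lambda}g\|_{L^2L^2}\lesssim(\nu/\ul\lambda)^{1/2}\|f\|\|g\|$ whenever $g$ has frequencies in $[\lambda/2,2\lambda]$ and $\nu\le c_0\ul\lambda$.

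(v) Let $\|f\|_{\rm sec}$ be the supremum of $\|1_\Theta(D)f\|_*$ over angular sectors $\Theta$ of aperture $\nu$. For small $\nu$,
\[
\nu^{-1/2}\|L\|_{L^4L^4}\lesssim\|f\|_*^{3/4}\|f\|_{\rm sec}^{1/4}.
\]
\end{lemma}

Let $\UU^p$ be the atomic space with atoms $\sum_k1_{[t_{k-1},t_k)}e^{-it\Lambda}f_k$, where the intervals form a finite partition of $\R$ and $\sum\|f_k\|^p\le1$. Let $\VV^2$ consist of the right-continuous $v$ for which $e^{it\Lambda}v$ has finite $2$-variation in $L^2$. Its norm is this variation plus $\|v\|_{L^\infty L^2}$. These are the spaces of \cite[Section 2]{HHK} with free waves adjoined. We recall from there that $\UU^2\subset\VV^2\subset\UU^p$ for $p>2$, and that, for $G\in L^1L^2$,
\begin{equation}\label{dual}
\Big\|\int_{-\infty}^te^{-i(t-\tau)\Lambda}G(\tau)\,d\tau\Big\|_{\UU^2}\lesssim\sup_{\|w\|_{\VV^2}\le1}\Big|\iint G\bar w\Big|.
\end{equation}
Multiplication by $1_{[t,t')}$ is bounded on both spaces.

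Fix an even Schwartz function $k$ with $\int k=1$ whose Fourier transform is supported in $[-1,1]$. For $M>0$ set
\begin{equation}\label{Q}
Q^<v(t)=\int Mk(M\tau)e^{-i\tau\Lambda}v(t-\tau)\,d\tau,\qquad Q^>=1-Q^<.
\end{equation}
These operators are bounded on $\VV^2$ and $L^\infty L^2$, and $Q^>$ annihilates free waves. Furthermore,
\begin{gather}
\|Q^>v\|_{L^2L^2}\lesssim\min\big(M^{-1/2}\|v\|_{\VV^2},\,M^{-1}\|\cL v\|_{L^2L^2}\big),\label{Q1}\\
\|Q^>b_\nu\|_{L^1L^\infty}\lesssim M^{-1}\jb{\nu/M}^2\|\cL b_\nu\|_{L^1L^\infty}.\label{Q2}
\end{gather}
The first bound in \eqref{Q1} is in \cite{HHK}. For the others, integrate by parts to get
\[
Q^>v=\int k_1(M\tau)e^{-i\tau\Lambda}\cL v(t-\tau)\,d\tau,
\]
with $k_1$ bounded and rapidly decreasing. Then use that the kernel of $e^{-i\tau\Lambda}\widetilde P_\nu$ has $L^1$ norm $O(\jb{\tau\nu}^2)$.

\begin{lemma}
Let $\gamma=\min(\ul\mu/\ul\lambda,\ul\lambda/\ul\mu)$. Then
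\begin{align}
\|v_\mu w_\lambda\|_{L^pL^{p'}}&\lesssim\gamma^{1/p}\|v_\mu\|_{\VV^2}\|w_\lambda\|_{\VV^2}&&(\gamma\le c_0,\ 2<p<\infty),\label{B1}\\
\|v_\mu w_\lambda\|_{L^2L^2}&\lesssim\gamma^{1/6}\|v_\mu\|_{\VV^2}\|w_\lambda\|_{\VV^2}&&(\mu,\lambda\le1/4),\label{B2}\\
\|v_\mu w_\lambda\|_{L^2L^2}&\lesssim\gamma^{1/4}\big(\|v_\mu\|_{\UU^2}+\|v_\mu\|_{L^2L^\infty}\big)\|w_\lambda\|_{\VV^2}.\label{B3}
\end{align}
\end{lemma}
\begin{proof}
For free waves, \eqref{B1} follows by interpolating Lemma \ref{linear}(iv) with the $L^\infty L^1$ bound. It passes to $\UU^p$ atoms, and hence to $\VV^2$. So do the $L^4L^4$ and $L^3L^6$ estimates. The cases $\gamma>c_0$ of \eqref{B2} and \eqref{B3} now follow from H\"older's inequality.

Let $\gamma\le c_0$. For \eqref{B2}, interpolate \eqref{B1} for $p=3$ with the $L^{3/2}L^3$ bound on the product. For \eqref{B3}, normalize $\|w_\lambda\|_{\VV^2}=1$, and start a new time interval whenever $e^{it\Lambda}w_\lambda$ has moved by $\gamma^{1/4}$. There are $O(\gamma^{-1/2})$ intervals. Thus $w_\lambda=w'+w''$ with $\|w'\|_{\UU^2}\lesssim\gamma^{-1/4}$ and $\|w''\|_{L^\infty L^2}\le\gamma^{1/4}$. Apply Lemma \ref{linear}(iv) to $w'$ and H\"older's inequality to $w''$.
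\end{proof}

With a large absolute constant $C_0$, define
\begin{gather*}
\|f\|_\cH=\|f\|+\|f\|_*,\qquad
\|f\|_{\cH_-}^2=\sum_\lambda\ul\lambda^{-1}\jb\lambda^{-18}\|f_\lambda\|^2,\\
\|v\|_X^2=\sum_\lambda\ul\lambda^{-1}\jb\lambda^{-18}\|v_\lambda\|_{\UU^2}^2,\qquad
\|v\|_Y^2=\sum_\lambda\ul\lambda^{-1}\jb\lambda^{-18}\|v_\lambda\|_{\VV^2}^2,\\
\|v\|_{\mathcal X}=\|v\|_X+\|v\|_{L^\infty L^2},\qquad
\|b\|_S=\sum_\nu\jb\nu^{C_0}\big(\nu^{-3/8}m_\nu+\nu^{-1}l_\nu\big),
\end{gather*}
where $m_\nu=\|b_\nu\|_{\UU^2}+\|b_\nu\|_{L^2L^\infty}$ and $l_\nu=\|\cL b_\nu\|_{L^1L^\infty}$.

\subsection{Trilinear estimates}
We say that a multiplier $A$ has order $j$ if $|\partial^\alpha A(\xi)|\lesssim_\alpha\jb\xi^j|\xi|^{-|\alpha|}$. Consider forms
\begin{equation}\label{T}
\cT(b,v,w)=\iint(A_0b)^\pm(A_1v)^\pm(A_2w)^\pm\,dx\,dt,
\end{equation}
where $A_0,A_1,A_2$ have orders $1,j,-j$ with $|j|\le1$, and $w$ has compact support in time. The order of $q^{\pm1}$ is $0$ if $T_i>0$ and $\mp1$ if $T_i=0$. Hence
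\[
\cT_\cB(b,v,w)=\iint\cB(b,v)\,|D|^{-1}\bar w
\]
is a finite sum of such forms.

Decompose $\cT$ into the terms $\cT(b_\nu,v_{\lambda_1},w_{\lambda_2})$. In a nonzero term the two largest frequencies are comparable. Let $\cT^{\rm lo}$ collect the terms with $\nu,\lambda_1,\lambda_2\le1/4$, let $\cT^{\rm hi}$ collect those with $\lambda_1,\lambda_2\ge64\jb\nu$, and let $\cT^{\rm mid}$ be the rest.

\begin{lemma}\label{tri}
We have
\begin{align}
|\cT^{\rm lo}(b,v,w)|&\lesssim\|b\|_Y\|v\|_Y\|w\|_Y,\label{lo}\\
|\cT^{\rm mid}(b,v,w)|&\lesssim\|b\|_S\|v\|_Y\|w\|_Y,\label{mid}\\
|\cT^{\rm hi}(b,v,w)|&\lesssim\|b\|_S\big(\|v\|_{\mathcal X}+\|\cL v\|_{L^2H^{-1}}\big)\sup_{\lambda\ge1}\lambda^8\|w_\lambda\|_{\VV^2}.\label{hi}
\end{align}
\end{lemma}
\begin{proof}
On dyadic pieces, the multipliers are convolutions with $L^1$ kernels whose norms have product $O(\jb\nu^2)$. We omit them, and also the conjugations. Let $\mu,\lambda$ be the smallest and largest frequencies, and take $M=c\mu\jb\mu^{-2}\ul\lambda^2$ with $c$ small. By Lemma \ref{linear}(i), the integral vanishes if all three factors carry $Q^<$. Each term thus equals
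\begin{equation}\label{split}
\iint b_\nu\,Q^>v_{\lambda_1}\,w_{\lambda_2}+\iint b_\nu\,Q^<v_{\lambda_1}\,Q^>w_{\lambda_2}+\iint Q^>b_\nu\,Q^<v_{\lambda_1}\,Q^<w_{\lambda_2}=:I_1+I_2+I_3.
\end{equation}
In each estimate we normalize the factors involving $v$ and $w$ on the right-hand side to be one.

\emph{Estimate of $\cT^{\rm lo}$.} By symmetry, let $\lambda_1=\mu$, so that $M\sim\mu\lambda^2$. Write $y_\lambda(v)=\lambda^{-1/2}\|v_\lambda\|_{\VV^2}$. By \eqref{Q1},
\begin{equation}\label{orth}
|I_1|\lesssim\ul\lambda^{-1}y_\mu(v)\|\widetilde P_\mu(b_\nu w_{\lambda_2})\|_{L^2L^2}.
\end{equation}
By orthogonality and the $L^4$ estimate, the sum over $\mu$ is $O(y_\nu(b)y_{\lambda_2}(w))$. By \eqref{Q1} and \eqref{B2},
\begin{equation}\label{gain}
|I_2|+|I_3|\lesssim(\mu/\lambda)^{1/6}y_\nu(b)y_\mu(v)y_{\lambda_2}(w).
\end{equation}
Summing over $\mu$ and then over $\nu\sim\lambda_2$ gives \eqref{lo}.

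\emph{Estimate of $\cT^{\rm mid}$.} Here $1/4<\lambda\lesssim\jb\nu$, and we may assume $\lambda_1\le\lambda_2$. Fix a small $c_1>0$. If $\lambda_1\ge c_1$, then $M^{-1}\lessapprox\nu^{-1}$. The bounds \eqref{Q1}, \eqref{Q2} and \eqref{B3} give
\[
|I_1|+|I_2|\lessapprox\nu^{-1/4}m_\nu,\qquad|I_3|\lessapprox\nu^{-1}l_\nu,
\]
and there are $O(\jb\nu)$ pairs $(\lambda_1,\lambda_2)$.

If $\lambda_1<c_1$, then $\nu\sim\lambda_2\gtrsim1$ and $M\sim\mu=\lambda_1$. Now \eqref{orth} gives $\sum_\mu|I_1|\lessapprox m_\nu$, and \eqref{B3} gives $|I_2|\lessapprox\mu^{1/4}m_\nu$. For $p=9/4$, interpolation of \eqref{Q1} and \eqref{Q2} yields
\[
\|Q^>b_\nu\|_{L^{p'}L^p}\lessapprox\mu^{-4/9-1/3}(m_\nu+l_\nu).
\]
By \eqref{B1}, the product of the other two factors has $L^pL^{p'}$ norm $\lessapprox\mu^{4/9+1/2}$. So $|I_3|\lessapprox\mu^{1/6}(m_\nu+l_\nu)$, and \eqref{mid} follows.

\emph{Estimate of $\cT^{\rm hi}$.} Here $\lambda_1\sim\lambda_2\sim\lambda$ and $M^{-1}\lessapprox\nu^{-1}$. By \eqref{Q1} and \eqref{B3},
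\begin{gather*}
\|Q^>v_{\lambda_1}\|_{L^2L^2}\lessapprox(\nu^{-1/2}\lambda^9)^{3/4}(\nu^{-1}\lambda)^{1/4}=\nu^{-5/8}\lambda^7,\\
\|b_\nu Q^<v_{\lambda_1}\|_{L^2L^2}\lesssim m_\nu\min(1,\nu^{1/4}\lambda^9)\le m_\nu\nu^{1/8}\lambda^{9/2}.
\end{gather*}
Using also \eqref{B3} for $b_\nu w_{\lambda_2}$ and \eqref{Q2} for $I_3$, we find
\[
|I_1|+|I_2|+|I_3|\lessapprox(\nu^{-3/8}m_\nu+\nu^{-1}l_\nu)\lambda^7\|w_{\lambda_2}\|_{\VV^2}.
\]
This is summable and proves \eqref{hi}.
\end{proof}

For long waves the norm $S$ will be small, but the norm $Y$ will not. We therefore measure the low frequency interaction directly. For an interval $I$ and $g\in\cH$, let
\[
[g]_I=\sup|\cT_\cB^{\rm lo}(e^{-it\Lambda}g,v,w)|,\qquad
|g|_I=\inf_{g=\sum g_j}\sum_j\big([g_j]_I\|g_j\|_*\big)^{1/2}.
\]
The supremum is over $v,w$ in the unit ball of $Y$ with compact time support in $I$. The infimum is over finite decompositions. Both quantities are subadditive and increase with $I$. By \eqref{lo}, and since frequencies above $1$ do not contribute,
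\begin{equation}\label{compare}
[g]_I\lesssim|g|_I\lesssim\|g\|_{\cH_-}\lesssim\|g\|_*.
\end{equation}

\begin{lemma}\label{free}
Let $g$ have frequencies in $[\nu/2,2\nu]$ with $\nu$ small, and let $L=e^{-it\Lambda}g$. For $0<\gamma\le1$ and $0<\tau\le\infty$,
\begin{equation}\label{free1}
[g]_I\lesssim\Big(\gamma^{1/6}+\frac1{\gamma^2\nu^3\tau}\Big)\|g\|_*+\gamma^{-1/6}\nu^{-1/2}\sup_{|t'|<\tau}\|L\|_{L^4((I+t')\times\R^2)}.
\end{equation}
Moreover,
\begin{equation}\label{free2}
|g|_\R\lesssim\|g\|_*^{15/16}\|g\|_{\rm sec}^{1/16}.
\end{equation}
\end{lemma}
\begin{proof}
Use \eqref{split} with $b=L$ and, by symmetry, $\lambda_1\le\lambda_2$. Then $I_3=0$ and $M\sim\nu\lambda_1\lambda_2$. Let $\beta$ be the supremum in \eqref{free1}. By \eqref{orth} and \eqref{gain}, the terms with $\lambda_1<\gamma\nu/64$ contribute $O(\nu^{-1/2}\beta+\gamma^{1/6}\|g\|_*)$.

For the other terms, $M\gtrsim\gamma\nu^3$. By \eqref{Q}, $Q^<v_{\lambda_1}$ is an average of functions with the same $\VV^2$ norm as $v_{\lambda_1}$, supported in translates $I+t'$. The translates with $|t'|\ge\tau$ have total weight $O((M\tau)^{-1})$. Hence \eqref{Q1} and the $L^4$ estimate give
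\[
|I_1|+|I_2|\lesssim\big(\nu^{-1/2}\beta+(\gamma\nu^3\tau)^{-1}\|g\|_*\big)y_{\lambda_1}(v)y_{\lambda_2}(w).
\]
Either $\lambda_1\sim\lambda_2$ or $\lambda_2\sim\nu$, so summation costs $O(\log(2/\gamma))$. This proves \eqref{free1}.

Take $\tau=\infty$, optimize in $\gamma$, and use Lemma \ref{linear}(v). We obtain $[g]_\R\lesssim\|g\|_*^{7/8}\|g\|_{\rm sec}^{1/8}$, which implies \eqref{free2}.
\end{proof}

\subsection{Estimates for the nonlinear system}
In the rest of this section $N$ is a sufficiently large multiple of $24$, and constants may depend on $N$.

\begin{proposition}\label{apriori}
There is $\delta_0>0$, and for each $0<\delta\le\delta_0$ there is $\kappa_0>0$, with the following property. Let $0<\kappa\le\kappa_0$ and $\Gamma=(\kappa^{-1}\partial_1,\kappa^{-2}\partial_2)$. Let $I$ be a closed, possibly unbounded, interval with left endpoint $t_0$. Suppose $W(t_0)=e^{-it_0\Lambda}g$, where $g,\Omega g\in H^\infty$ and
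\begin{equation}\label{hyp}
\|\Gamma^\alpha g\|_\cH+\kappa\|\Omega g\|_\cH\le\kappa^{-1/100},\qquad|\Gamma^\alpha g|_I\le\delta\qquad(|\alpha|\le N).
\end{equation}
Then the smooth solution exists on $I$, and for $t\in I$,
\begin{gather*}
\max_{|\alpha|\le N}\|\Gamma^\alpha W(t)\|_\cH\lesssim\max_{|\alpha|\le N}\|\Gamma^\alpha g\|_\cH,\qquad\|\Omega W(t)\|_\cH\lesssim\|\Omega g\|_\cH,\\
\max_{|\alpha|\le N}\|\Gamma^\alpha(e^{it\Lambda}W(t)-g)\|_{\cH_-}\lesssim\delta.
\end{gather*}
The constants do not depend on $\delta$, $\kappa$ or $I$. If $I$ is unbounded, then $e^{it\Lambda}W(t)$ converges in $L^2$ as $t\to\infty$.
\end{proposition}

The proof is a continuity argument based on three lemmas. Consider the solution on $I'=[t_0,t']\subset I$, and extend it continuously by free waves on both sides. Put $B=\kappa^{-1/50}$ and assume
\begin{equation}\label{boot}
\max_{|\alpha|\le N}\|\Gamma^\alpha W\|_{\mathcal X}+\kappa\|\Omega W\|_{\mathcal X}\le B,\qquad
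\eta:=\max_{|\alpha|\le N}\|\Gamma^\alpha(W-e^{-it\Lambda}g)\|_X\le\delta.
\end{equation}
Set
\[
e_\nu=\jb{\nu/\kappa}^{-N/24},\qquad \dd(t)=\sum_{|\beta|\le2N/3}\|\Gamma^\beta(\rho,\bu)(t)\|_{L^{48}\cap L^\infty}.
\]

\begin{lemma}\label{decay}
Under \eqref{boot}, $\|\dd\|_{L^2\cap L^\infty}\lesssim\kappa^{1/3}$. If $b=\Gamma^\beta W$ with $|\beta|\le N/2$, then
\begin{equation}\label{bnu}
m_\nu\lesssim B\nu^{1/2}e_\nu,\qquad\|b\|_S\lesssim\kappa^{1/10}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Delta_j$, $j\ge0$, be an inhomogeneous Littlewood--Paley decomposition in $(\xi_1/\kappa,\xi_2/\kappa^2)$. Then $\Delta_jW_\nu=0$ unless $2^j\gtrsim\jb{\nu/\kappa}$. The commutator $[\Omega,\Delta_j]$ is a multiplier of size $O(\kappa^{-1})$. Hence
\[
\|\Delta_jW_\nu\|_{\UU^2}\lessapprox B\nu^{1/2}2^{-jN},\qquad\|\Omega\Delta_jW_\nu\|_{\UU^2}\lessapprox B\nu^{1/2}\kappa^{-1}.
\]
The part with angular frequency $\jb m\sim\ell$ therefore has $\UU^2$ norm $\lessapprox B\nu^{1/2}\min(2^{-jN},(\kappa\ell)^{-1})$. Lemma \ref{linear}(iii) extends to $\UU^2$ atom by atom. Summing it over dyadic $\ell$, we get
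\[
\|\Delta_jW_\nu\|_{L^2L^\infty}\lessapprox B\nu^{1/2}(\nu/\kappa)^{1/6}2^{-5jN/6},\qquad
\|\Delta_jW_\nu\|_{L^2L^{48}}\lessapprox B\nu^{5/8}\kappa^{-1/4}2^{-3jN/4}.
\]
Applying $\Gamma^\beta$ costs $2^{j|\beta|}$. For large $N$ and $|\beta|\le2N/3$, summation in $j$ gives
\[
m_\nu\lesssim B\nu^{1/2}e_\nu,\qquad\|b_\nu\|_{L^2L^{48}}\lesssim B\nu^{5/8}\kappa^{-1/4}e_\nu.
\]
With Bernstein's inequality, this yields $\|\dd\|_{L^2\cap L^\infty}\lesssim B\kappa^{3/8}\le\kappa^{1/3}$.

Now let $|\beta|\le N/2$. By \eqref{series} and \eqref{W}, $\cL b$ is a sum of terms $|D|AG$, with $A$ of order $0$ and $\|G\|_{W^{N/12,24}}\lesssim\dd^2$. Bernstein's inequality gives $l_\nu\lesssim\nu^{13/12}\jb\nu^{-N/12}\kappa^{2/3}$. Thus $\|b\|_S\lesssim B\kappa^{1/8}+\kappa^{2/3}\lesssim\kappa^{1/10}$.
\end{proof}

Let $\mathcal Z$ be either of the two families $\{\Gamma^\alpha W:|\alpha|\le N\}$ and $\{\Omega W\}$. Put
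\[
E(t)=\max_{Z\in\mathcal Z}\|Z(t)\|,\qquad z=\max_{Z\in\mathcal Z}\|Z\|_{\mathcal X},\qquad z_0=\max_{Z\in\mathcal Z}\|Z(t_0)\|_\cH.
\]
The norm $\|qf\|$ is equivalent to the $L^2$ norm if $T_i>0$ and to the $H^{-1}$ norm if $T_i=0$. In both cases,
\begin{equation}\label{prod}
\|q(af)\|\lesssim\|a\|_{W^{1,\infty}}\|qf\|.
\end{equation}

\begin{lemma}\label{duhamel}
Under \eqref{boot},
\[
\max_{Z\in\mathcal Z}\|Z\|_X\lesssim z_0+(\delta+\kappa^{1/10})z,\qquad\eta\lesssim\delta^2+\kappa^{1/10}B.
\]
\end{lemma}
\begin{proof}
Differentiate \eqref{W}, using rotation invariance in the case of $\Omega$. On $I'$, $\cL Z$ is a finite combination of terms
\[
\cB(b,Z'),\qquad b=\Gamma^\beta W,\quad|\beta|\le N/2,\quad Z'\in\mathcal Z,
\]
plus a remainder $|D|R$. In each product, bound the factor with the most derivatives by $E$ and the others by $\dd$. By \eqref{series} and \eqref{prod}, this gives $\|R\|\lesssim\dd^2E$ and $\|\cL Z\|_{H^{-1}}\lesssim\dd E$. The Duhamel integral of $|D|R$ thus has $X$ norm $\lesssim\|R\|_{L^1L^2}\lesssim\kappa^{2/3}z$.

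By \eqref{dual}, it remains to bound $\cT_\cB(b,Z',w)$ for $w$ supported in $I'$ with
\[
\sum_\lambda\ul\lambda^{-1}\jb\lambda^{16}\|w_\lambda\|_{\VV^2}^2\lesssim1.
\]
The parts $\cT_\cB^{\rm mid}$ and $\cT_\cB^{\rm hi}$ are $O(\kappa^{1/10}z)$, by Lemmas \ref{tri} and \ref{decay}. In $\cT_\cB^{\rm lo}$, split $b$ into its free part and a part of size $\eta\le\delta$ in $X$. By \eqref{lo}, \eqref{compare} and \eqref{hyp}, we get $O(\delta z)$. This proves the first estimate.

For the second, split $Z'=\Gamma^{\beta'}W$ in the same way. The terms with at most one free factor are $O(\delta^2)$. For two free waves, the symmetry of $\cB$ gives
\[
|\cT_\cB^{\rm lo}(e^{-it\Lambda}g_1,e^{-it\Lambda}g_2,w)|\lesssim\min\big([g_1]_I\|g_2\|_*,[g_2]_I\|g_1\|_*\big)\le\prod_{j=1}^2\big([g_j]_I\|g_j\|_*\big)^{1/2}.
\]
By bilinearity, the right-hand side may be replaced by $|g_1|_I|g_2|_I$. For $g_1=\Gamma^\beta g$ and $g_2=\Gamma^{\beta'}g$, this is at most $\delta^2$.
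\end{proof}

\begin{lemma}\label{energy}
Under \eqref{boot}, let $Z\in\mathcal Z$ be $\Omega W$ or $\Gamma^\alpha W$ with $\alpha\ne0$. Then $\|Z\|_{L^\infty L^2}^2\lesssim z_0^2+\kappa^{1/10}z^2$.
\end{lemma}
\begin{proof}
\emph{The energy identity.} Write $Z=q\sigma-i|D|^{-1}\nabla\cdot\bv$, with $\sigma,\bv$ real and $\bv$ irrotational. Put
\[
\zeta=\sigma/n,\qquad\chi=(e^\phi-\Delta)^{-1}\sigma,\qquad D_t=\partial_t+\bu\cdot\nabla.
\]
Differentiating \eqref{EP} gives
\begin{equation}\label{lin}
\begin{gathered}
nD_t\zeta=\partial_t\sigma+\nabla\cdot(\sigma\bu)=-\nabla\cdot(n\bv+G_1),\\
D_t\bv+\bv\cdot\nabla\bu+\nabla(T_i\zeta+\chi+G_2)=0.
\end{gathered}
\end{equation}
For $Z=\Omega W$ we have $G_1=0$ and $G_2=0$. Otherwise $G_1$ and $G_2$ consist of those terms of $\Gamma^\alpha(\rho\bu)$ and $\Gamma^\alpha(\frac12|\bu|^2+T_i\log n+\phi)$ in which at least two factors are differentiated. Since $\partial_j=\kappa^j\Gamma_j$, no factor in $\nabla\cdot G_1$ or $\nabla G_2$ carries more than $N$ derivatives. Let $G_2'$ be the quadratic part of $G_2$. Then
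\begin{equation}\label{G}
\|q\nabla\cdot G_1\|+\|\nabla G_2\|+\|q(\zeta-\sigma)\|+\|\chi-K\sigma\|_{H^2}\lesssim\dd E,\qquad\|\nabla(G_2-G_2')\|\lesssim\dd^2E.
\end{equation}
Here we used \eqref{series}, \eqref{prod} and $\chi-K\sigma=-K((e^\phi-1)\chi)$.

The energy $\mathcal E=\frac12\int(n|\bv|^2+T_in\zeta^2+\sigma\chi)$ is comparable to $\|Z\|^2$. By \eqref{lin} and integration by parts,
\begin{align*}
\frac{d\mathcal E}{dt}=\int\Big\{&\sum_{j,k}\partial_ju_k\,(\partial_j\chi\,\partial_k\chi-nv_jv_k)-\frac12(\nabla\cdot\bu)|\nabla\chi|^2-\frac12\big(\partial_te^\phi+\nabla\cdot(e^\phi\bu)\big)\chi^2\\
&-n\bv\cdot\nabla G_2-(T_i\zeta+\chi)\nabla\cdot G_1\Big\}\,dx.
\end{align*}
Since $(e^\phi-\Delta)\partial_t\phi=-\nabla\cdot(n\bu)$, we have
\[
\partial_te^\phi+\nabla\cdot(e^\phi\bu)=(1-K)\nabla\cdot\bu+O(\dd^2)\quad\text{in }L^\infty.
\]
By \eqref{G}, we may also replace $n,T_i\zeta,\chi,G_2$ by $1,T_i\sigma,K\sigma,G_2'$. The total error is $O(\dd^2E^2)$, whose time integral is $O(\kappa^{2/3}z^2)$.

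The integral of the remaining cubic terms over $[t_0,t)$ is a bounded combination of forms \eqref{T}, restricted to that interval, with arguments
\[
(c,Z',Z''),\qquad c=\kappa\Gamma^\beta W,\quad1\le|\beta|\le N/2.
\]
Here $Z',Z''\in\mathcal Z$ each carry at least one derivative. By Lemmas \ref{tri} and \ref{decay}, the parts $\cT^{\rm lo}$ and $\cT^{\rm mid}$ are $O(\kappa Bz^2)$. The bound \eqref{hi} loses derivatives, so we treat $\cT^{\rm hi}$ by a normal form.

\emph{Transport equations at high frequency.} Put $\widetilde Z=q\zeta-i|D|^{-1}\nabla\cdot\bv$. By \eqref{lin} and \eqref{G},
\[
\|\widetilde Z-Z\|+\|q(D_t\zeta+\nabla\cdot\bv)\|+\|D_t\bv+q^2\nabla\zeta\|\lesssim\dd E.
\]
For $A$ of order $j$ and $\lambda\ge1$, let $Y_\lambda=\lambda^{-j}AP_\lambda\widetilde Z$. We claim that
\begin{equation}\label{Y}
(\cL+\bu\cdot\nabla)Y_\lambda=R_\lambda,\qquad\sum_{\lambda\ge1}\|Y_\lambda\|^2\lesssim E^2,\qquad\sum_{\lambda\ge1}\|R_\lambda\|^2\lesssim\dd^2E^2.
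\end{equation}
Indeed, for a multiplier $P\in S^m_{1,0}$ with $m\in\{-1,0\}$, the symbolic calculus shows that $[P,\bu\cdot\nabla]$ maps $H^m$ to $L^2$ with norm $\lesssim\|\bu\|_{W^{C,\infty}}\lesssim\dd$. Apply this to $\sum_{\lambda\ge1}\pm\lambda^{-j}AP_\lambda$, composed with $q$ or with $|D|^{-1}\nabla$. Averaging over the signs gives \eqref{Y}.

\emph{Estimate of $\cT^{\rm hi}$.} Replacing $Z',Z''$ by $\widetilde Z',\widetilde Z''$ costs at most $\sum_\nu\jb\nu^C\int\|c_\nu\|_{L^\infty}\dd E^2\,dt$. We are left with bounded multiples of
\[
\int_{t_0}^t\!\int a^\pm Y_1^\pm Y_2^\pm,\qquad a=A_0c_\nu,
\]
where $Y_1,Y_2$ satisfy \eqref{Y} with sources $R_1,R_2$ and have frequencies $\lambda_1\sim\lambda_2\ge64\jb\nu$. Let $\xi'$ and $\xi$ be the frequencies of the first two factors. The phase is $\Psi=\pm\Lambda(\xi')\pm\Lambda(\xi)\pm\Lambda(\xi+\xi')$, with the signs of the three factors. We take derivatives in the variables $(\xi'/\nu,\xi/\lambda_1)$.

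If the last two signs differ, all derivatives of $\Psi$ are $O(\nu)$, and $|\Psi|\gtrsim\nu\jb\nu^{-2}$. If they agree, all derivatives are $O(\Lambda(\lambda_1))$, and $|\Psi|\gtrsim\Lambda(\lambda_1)\gtrsim1$. In both cases, the kernel $k(y,y')$ of the symbol $\widetilde P_\nu(\xi')\widetilde P_{\lambda_1}(\xi)/\Psi$ satisfies
\begin{equation}\label{k}
\iint\big(|k|+|y'||\nabla_{y'}k|\big)\,dy\,dy'\lessapprox\nu^{-1}.
\end{equation}
Define
\[
\mathcal N=\iiint k(y,x-x')\,a^\pm(x-y)\,Y_1^\pm(x')\,Y_2^\pm(x)\,dy\,dx'\,dx.
\]
In $d\mathcal N/dt$, the terms containing $\Lambda$ add up to $-i\int a^\pm Y_1^\pm Y_2^\pm$. Integrate the two transport terms by parts. They give the same integral as $\mathcal N$, with $ka^\pm$ replaced by
\[
\big(\nabla\cdot\bu(x)+\nabla\cdot\bu(x')\big)ka^\pm+\big(\bu(x)-\bu(x')\big)\cdot\nabla_{y'}k\,a^\pm+k\,\bu(x)\cdot\nabla a^\pm.
\]
Hence \eqref{k} and the Cauchy--Schwarz inequality give $|\mathcal N|\lessapprox\nu^{-1}\|c_\nu\|_{L^\infty}\|Y_1\|\|Y_2\|$ and
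\begin{align*}
\Big|\frac{d\mathcal N}{dt}+i\int a^\pm Y_1^\pm Y_2^\pm\Big|\lessapprox{}&\nu^{-1}\big(\|\cL c_\nu\|_{L^\infty}+\dd\|c_\nu\|_{L^\infty}\big)\|Y_1\|\|Y_2\|\\
&+\nu^{-1}\|c_\nu\|_{L^\infty}\big(\|R_1\|\|Y_2\|+\|Y_1\|\|R_2\|\big).
\end{align*}
Sum over $\lambda_1\sim\lambda_2$ at fixed time, and then integrate. Including the replacement error, we obtain
\[
|\cT^{\rm hi}|\lesssim z^2\sum_\nu\jb\nu^C\nu^{-1}\big(\|c_\nu\|_{L^\infty L^\infty}+\|\cL c_\nu\|_{L^1L^\infty}+\kappa^{1/3}\|c_\nu\|_{L^2L^\infty}\big).
\]
By Bernstein's inequality, the first two terms sum to $O(\|c\|_S)=O(\kappa)$. For the third we use $|\beta|\ge1$. At frequency $\nu$, one factor $\Gamma_j$ costs at most $C\nu\kappa^{-2}$. So \eqref{bnu} gives
\[
\|c_\nu\|_{L^2L^\infty}\lesssim\min(\kappa,\nu/\kappa)B\nu^{1/2}e_\nu.
\]
Since $\sum_\nu\nu^{-1/2}\min(\kappa,\nu/\kappa)\lesssim1$, the third term sums to $O(\kappa^{1/3}B)$. This proves the lemma.
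\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{apriori}}]
The norms in \eqref{boot} are continuous in $t'$, because $\cL Z\in L^1_{\rm loc}\cH$ for every $Z\in\mathcal Z$. For small $\kappa$, \eqref{boot} holds strictly at $t'=t_0$. Note that $\|W\|_{L^\infty L^2}\lesssim\|W\|_X+\|\Gamma W\|_{L^\infty L^2}$. Lemmas \ref{duhamel} and \ref{energy} therefore give, for each family,
\[
z\lesssim z_0+(\delta+\kappa^{1/20})z,\qquad\eta\lesssim\delta^2+\kappa^{2/25}.
\]
Choose $\delta_0$ and then $\kappa_0$ small. We get $z\lesssim z_0$ and $\eta\le\delta/2$, which strictly improves \eqref{boot}. By Lemma \ref{decay}, $n$ stays close to $1$. Thus the solution continues throughout $I$ with the stated bounds.

If $I$ is unbounded, each $e^{it\Lambda}W_\lambda$ has finite $2$-variation on $I$ and so converges. The bounds in $\cH$ and $H^1$ control the low and high frequency tails, which gives convergence in $L^2$.
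\end{proof}

\section{Proof of Theorem \ref{main}}

Define the profiles
\[
F^\e(s)=e^{is\Lambda_\e}\mathsf W(s),\qquad F(s)=2V\big(\Pi_+f_+(s)+\Pi_-f_-(s)\big),
\]
so that $e^{it\Lambda}W(t)=\Sigma F^\e(s)$. By Proposition \ref{chen}, the set $\{F(s):s\ge0\}$ is precompact in $L^2$. From \eqref{data},
\[
\widehat{F^\e}(0,\xi)=q(\e^{1/2}|\xi|_\e)\,\widehat{r^\e}+\frac{\xi_1\widehat{w_1^\e}+\e^{1/2}\xi_2\widehat{w_2^\e}}{|\xi|_\e}.
\]
This is $O(\jb\xi^{-k})$ for every $k$, uniformly in $\e$. By dominated convergence, $F^\e(0)\to F(0)$ in every $H^m$. In this section, indicator functions act as Fourier multipliers.

\begin{lemma}\label{initial}
For every $\alpha$, all small $\e$ and all dyadic $\nu\le1$,
\begin{gather*}
\|\Sigma\partial^\alpha F^\e(0)\|_\cH+\e^{1/2}\|\Omega\Sigma F^\e(0)\|_\cH\lesssim|\log\e|^{1/2},\\
|\Sigma\partial^\alpha F^\e(0)|_\R\lesssim1,\qquad|\Sigma1_{|\xi|_\e<\nu}F^\e(0)|_\R\lesssim\nu^{1/16}.
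\end{gather*}
\end{lemma}
\begin{proof}
Suppose $|\hat f|\lesssim\jb\xi^{-2}$, and let $g=\Sigma1_{\nu\le|\xi|_\e<2\nu}f$ with $\nu\le1$. Then $\|g\|_*^2\lesssim\min(1,\nu\e^{-1/2})$. The function $g$ has frequency about $\e^{1/2}\nu$. The part of its spectrum in a sector of aperture $\e^{1/2}\nu$ corresponds to a set of $\xi$ of area $O(\nu^3)$. Hence $\|g\|_{\rm sec}\lesssim\nu$, and \eqref{free2} gives $|g|_\R\lesssim\nu^{1/16}$. The part of $\Sigma f$ with $|\xi|_\e\ge1$ is bounded in $\cH$. Summing in $\nu$ proves the bounds that do not involve $\Omega$.

For the remaining bound, use $\Omega\Sigma f=\Sigma(\e^{1/2}y_1\partial_2f-\e^{-1/2}y_2\partial_1f)$ for $f=r^\e,w_j^\e$. The field $\Omega$ commutes with $q$, and $[\Omega,D_j/|D|]$ is a bounded multiplier.
\end{proof}

\begin{lemma}\label{finite}
Let $S<\infty$. Suppose that for small $\e$ the solution exists for $0\le s\le S$, with $F^\e$ uniformly bounded in $H^{10}$. Then $F^\e\to F$ in $C([0,S];L^2)$, and
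\begin{equation}\label{div}
\big\||D|_\e^{-1}\big(F^\e(s)-F^\e(0)\big)\big\|_{H^5}\le C_S\qquad(0\le s\le S).
\end{equation}
\end{lemma}
\begin{proof}
The rescaled form of \eqref{W} shows that $|D|_\e^{-1}\partial_sF^\e$ is bounded in $H^5$, which gives \eqref{div}. Together with the convergence of $F^\e(0)$, this implies
\begin{equation}\label{tight}
\sup_{s\le S}\big\|\e^{1/2}\partial_2|D|_\e^{-1}F^\e\big\|_{H^4}\to0,\qquad
\lim_{\nu\to0}\limsup_{\e\to0}\sup_{s\le S}\|1_{|\xi_1|<\nu}F^\e\|=0.
\end{equation}
We have $\hat{\mathsf u}=V\sgn(\xi_1)|\xi|_\e^{-1}(\xi_1,\e^{1/2}\xi_2)(\hat p_+-\hat p_-)$, so \eqref{nu} holds in $H^4$. In the variables $y$, the symbols $q^{\pm1}-V^{\pm1}$ and $K-1$ are $O(\e|\xi|^2)$. Also $0\le|\xi|_\e-|\xi_1|\le\e^{1/2}|\xi_2|$, and $h$ contributes $O(\e)$. Thus \eqref{p} holds in $L^2$, uniformly on $[0,S]$.

By \eqref{omega}, $e^{\mp is(\omega_\e-\omega)}\to1$ strongly on each $H^m$, uniformly for $s\le S$. Hence $\widetilde a_\pm^\e$ satisfies \eqref{p} with the right-hand side $\mp\frac V2\partial_1(\widetilde a_\pm^\e)^2+o(1)$. Put $d_\pm=p_\pm-\widetilde a^\e_\pm$. Integration by parts gives
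\begin{equation}\label{gron}
\frac d{ds}\|d_\pm\|^2\le C\|d_\pm\|^2+C\|p_\mp\partial_1d_\pm\|+o(1).
\end{equation}
We claim that $p_\mp\partial_1d_\pm\to0$ in $L^2([0,S]\times\R^2)$. By \eqref{tight} and the Sobolev bounds, we may restrict both factors to a fixed compact set of frequencies in $\xi_1\ne0$, where $\omega_\e$ is bounded. In its own moving frame, each factor is then bounded in $W^{1,\infty}_sH^1_y$. It is therefore dominated there by a function $E_j(y)$, $j=1,2$, which is bounded in $L^4_{y_2}L^2_{y_1}$. The claim follows from
\[
\int_\R\!\int E_1(y_1-Vs/\e,y_2)^2E_2(y_1+Vs/\e,y_2)^2\,dy\,ds\lesssim\e\|E_1\|^2_{L^4_{y_2}L^2_{y_1}}\|E_2\|^2_{L^4_{y_2}L^2_{y_1}}.
\]
Gronwall's inequality in \eqref{gron} now gives $d_\pm\to0$ in $C([0,S];L^2)$, that is, $F^\e\to F$.
\end{proof}

The next lemma is where Proposition \ref{chen} and Lemma \ref{miura} enter.

\begin{lemma}\label{partition}
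For every $\delta>0$ there are times $0=s_0<\dots<s_J<s_{J+1}=\infty$, independent of $\e$, with the following property. Let $I_j$ be the closure of $\e^{-3/2}[s_j,s_{j+1})$. If $0\le j\le J$ and the hypothesis of Lemma \ref{finite} holds with $S=s_j$, then
\[
\limsup_{\e\to0}|\Sigma F^\e(s_j)|_{I_j}<\delta.
\]
The time $s_J$ can be taken arbitrarily large.
\end{lemma}
\begin{proof}
\emph{Low frequencies of $F$.} For dyadic $\nu\le1\le R$, let $F_{\nu,R}$ be the part of $F(s)$ with
\[
\nu\le|\xi_1|<2\nu,\qquad R\le1+|\xi_2/\xi_1|<2R.
\]
Let $\e$ be small in terms of $R$. Then $\Sigma F_{\nu,R}$ has frequencies in $[\e^{1/2}\nu,4\e^{1/2}\nu]$. Within a sector of aperture $2\e^{1/2}\nu$, we have $|\xi_2/\xi_1-p|\lesssim\nu$ for some $p$ with $\jb p\sim R$. Lemma \ref{miura} gives $\|\Sigma F_{\nu,R}\|_{\rm sec}^2\lesssim\nu/R$. The spectrum is covered by $O(R/\nu)$ such sectors, so $\|\Sigma F_{\nu,R}\|_*\lesssim1$. By \eqref{free2},
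\[
|\Sigma F_{\nu,R}|_\R\lesssim(\nu/R)^{1/32}.
\]
For fixed $s$ and $\nu$, the tail $\sum_{R>R_1}\Sigma F_{\nu,R}$ tends to zero in $\|\cdot\|_*$ as $R_1\to\infty$, uniformly in $\e$. Hence, for dyadic $\nu_1<\nu_0\le1$,
\begin{equation}\label{lowF}
\limsup_{\e\to0}|\Sigma1_{\nu_1\le|\xi_1|<\nu_0}F(s)|_\R\le C\nu_0^{1/32},
\end{equation}
with $C$ independent of $s$ and $\nu_1$. Fix $\nu_0$ so that the right-hand side is at most $\delta/5$.

\emph{The other frequencies of $F$.} By precompactness and \eqref{compare}, there are finitely many functions $\varphi$ with $\hat\varphi\in C_c^\infty(\{|\xi_1|>\nu_0\})$ such that, for each $s$, one of them satisfies
\[
|\Sigma(1_{|\xi_1|\ge\nu_0}F(s)-\varphi)|_\R\le\delta/5\quad\text{for all }\e.
\]
Each $\Sigma\varphi$ has a bounded number of dyadic pieces, at frequencies $\nu\sim\e^{1/2}$. Let $L$ be the free evolution of one piece. It has $L^2$ norm $O(\e^{1/4})$ and, by Lemma \ref{linear}(ii), $L^\infty$ norm $O(\e\jb s^{-1})$. For any interval $\mathcal I$ of slow times we get
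\[
\nu^{-1/2}\|L\|_{L^4(\e^{-3/2}\mathcal I\times\R^2)}\le C_\varphi\Big(\int_{\mathcal I}\jb s^{-2}ds\Big)^{1/4}.
\]
Apply \eqref{free1} with a small fixed $\gamma$. Take $\tau=\e^{-3/2}s_J/2$ on the last interval and $\tau=\infty$ on the others. If $s_J$ is large and the other intervals are short, then $|\Sigma\varphi|_{I_j}\le\delta/5$ for all $j$, all $\varphi$ and small $\e$. This fixes the partition.

\emph{Passage to $F^\e$.} By Lemma \ref{initial}, \eqref{div} and \eqref{compare},
\[
|\Sigma1_{|\xi|_\e<\nu_1}F^\e(s_j)|_\R\le C\nu_1^{1/16}+C_{s_j}\nu_1^{1/2}\le\delta/5
\]
for a small fixed $\nu_1$. The difference $1_{|\xi|_\e\ge\nu_1}F^\e(s_j)-1_{|\xi_1|\ge\nu_1}F(s_j)$ tends to zero in $L^2$ and has spectrum in $|\xi|_\e\ge\nu_1$. Its image under $\Sigma$ therefore tends to zero in $\|\cdot\|_*$. The four remaining contributions add up to at most $4\delta/5$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
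\emph{Part 1).} Fix $N$ and $\delta\le\delta_0$ as in Proposition \ref{apriori}, and take the partition of Lemma \ref{partition}. We prove by induction on $j$ that, for small $\e$, the solution exists up to the slow time $s_j$ and satisfies there, for $|\alpha|\le N$,
\begin{equation}\label{ind}
\begin{gathered}
\|\Sigma\partial^\alpha F^\e\|_\cH+\e^{1/2}\|\Omega\Sigma F^\e\|_\cH\le C_j|\log\e|^{1/2},\\
\|\Sigma\partial^\alpha(F^\e-F^\e(0))\|_{\cH_-}\le C_j.
\end{gathered}
\end{equation}
The case $j=0$ is Lemma \ref{initial}. Assume \eqref{ind} for some $j\le J$. A comparison of weights shows that
\begin{equation}\label{weak}
\|f\|_{H^{-10}}\lesssim\|\Sigma f\|_{\cH_-}.
\end{equation}
So $F^\e$ is bounded in $H^{N-10}$, and Lemmas \ref{finite} and \ref{partition} apply.

Put $g=\Sigma F^\e(s_j)$ and $\kappa=\e^{1/2}/\vartheta$, where $\vartheta\in(0,1)$ will be independent of $\e$. Then
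\[
\Gamma^\alpha g=\vartheta^{\alpha_1+2\alpha_2}\Sigma\partial^\alpha F^\e(s_j).
\]
For $\alpha\ne0$, Lemma \ref{initial}, \eqref{ind} and \eqref{compare} give $|\Gamma^\alpha g|_{I_j}\lesssim\vartheta(1+C_j)$. This is at most $\delta$ once $\vartheta$ is fixed small enough. For $\alpha=0$ we use Lemma \ref{partition}. The first condition in \eqref{hyp} follows from \eqref{ind} for small $\e$. Proposition \ref{apriori} on $I_j$ now gives \eqref{ind} for $j+1$. After $J+1$ steps the solution is global and scatters, and
\begin{equation}\label{unif}
\sup_{s\ge0}\|F^\e(s)\|_{H^{N-10}}\le C\quad\text{for small }\e.
\end{equation}

\emph{Part 2).} On $[0,s_J]$, Lemma \ref{finite} gives $F^\e\to F$. For $s\ge s_J$, Proposition \ref{apriori} and \eqref{weak} give $\|F^\e(s)-F^\e(s_J)\|_{H^{-10}}\le C\delta$, with $C$ independent of $\delta$ and $\vartheta$. Therefore
\[
\limsup_{\e\to0}\sup_{s\ge0}\|F^\e(s)-F(s)\|_{H^{-10}}\le C\delta+\sup_{s\ge s_J}\|F(s)-F(s_J)\|.
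\]
We may take $\delta$ arbitrarily small and $s_J$ arbitrarily large, so the left-hand side is zero. Now use \eqref{unif} for one fixed $\delta$, with $N$ arbitrarily large. By interpolation,
\[
\sup_{s\ge0}\|F^\e(s)-F(s)\|_{H^m}\to0
\]
for every $m$, and $\{F(s)\}$ is precompact in every $H^m$. The convergence means that $p_\pm-\widetilde a_\pm^\e\to0$ in $L^\infty([0,\infty);H^m)$.

The errors in \eqref{nu} are obtained from $p_\pm$ by multipliers that are $O(\jb\xi)$ and tend to zero almost everywhere. These multipliers commute with $e^{-is\Lambda_\e}$. By precompactness, the errors tend to zero in $H^m$, uniformly for $s\ge0$. Finally, $\Phi-\mathsf n=O(\e)$ in $H^m$ by \eqref{series} and \eqref{unif}. This proves 2).

\emph{Part 3).} By 2), the convergence in 3) holds if and only if, for both signs,
\[
\|a_\pm^\e(s)-a_\pm(s)\|_{H^m}=\big\|\big(e^{\mp is(\omega_\e-\omega)}-1\big)f_\pm(s)\big\|_{H^m}\to0
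\]
uniformly for $s\le S_\e$. If $\e S_\e\to0$, this follows from \eqref{omega} and precompactness.

Otherwise, there is $\tau>0$ such that $S_\e\ge\tau/\e$ along a sequence. At $s=\tau/\e$, the $L^2$ norm of the difference tends to
\[
\big\|\big(e^{\mp i\tau\omega^{(1)}}-1\big)f_\pm(\infty)\big\|.
\]
The level sets of $\omega^{(1)}$ have measure zero, and $\|f_\pm(\infty)\|=\|a_\pm(0)\|$. The limit is therefore positive for at least one sign.
\end{proof}

\appendix
\section{Proof of Lemma \ref{linear}}

With $\varsigma=(1+r^2)^{-1}$, direct computation gives
\[
\Lambda'(r)=\frac{T_i+\varsigma^2}{q},\qquad\Lambda''(r)=-\frac{r\varsigma^2(3\varsigma^2+4T_i\varsigma-T_i)}{q^3}.
\]
In particular,
\begin{equation}\label{speed}
\jb r^{-3}\lesssim\Lambda'(r)\le q(r)\le V-c\ul r^2,\qquad\Lambda'(r)\ge V-Cr^2.
\end{equation}
For $T_i>0$, $\Lambda''$ has exactly one positive zero, which is simple and larger than $\sqrt3$. For $T_i=0$ it has none. Away from this zero, $|\Lambda''(r)|\gtrsim r\jb r^{-5}$.

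\emph{Proof of (i).} Let $r_1\le r_2\le r_3\le r_1+r_2$ be the lengths. Since $\Lambda$ increases and $q$ decreases, the quantity to be estimated is at least
\[
\Lambda(r_1)+\Lambda(r_2)-\Lambda(r_1+r_2)\ge r_1\big(q(r_1)-q(r_1+r_2)\big)\gtrsim\frac{r_1r_2^2}{\jb{r_1}^2\jb{r_2}^2}.
\]

\emph{Proof of (ii).} Let $g\in C^1$ be supported in $[\nu/4,4\nu]$ and let $a\in\R$. Van der Corput's lemma gives
\begin{equation}\label{vdc}
\Big|\int e^{-it\Lambda(r)+iar}g(r)\,dr\Big|\lessapprox|t|^{-1/3}\|g'\|_{L^1}.
\end{equation}
Indeed, near the zero of $\Lambda''$ we use the third derivative. Elsewhere we combine the bound $(\nu|t|)^{-1/2}\|g'\|_{L^1}$, given by the second derivative, with the trivial bound $\nu\|g'\|_{L^1}$.

We also need the Bessel functions. For $|m|\le\ell$ and $x\ge\ell^2\ge1$,
\begin{equation}\label{bessel}
J_m(x)=x^{-1/2}\operatorname{Re}\big(e^{ix}\beta_m(x)\big),\qquad|\beta_m|+x|\beta_m'|+x|\beta_m''|\lesssim1.
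\end{equation}
To see this, put $w=x^{1/2}J_m$ and $\beta_m=e^{-ix}(w-iw')$. Bessel's equation gives $\beta_m'=-ie^{-ix}(m^2-\frac14)x^{-2}w$. Since $|w|\le|\beta_m|$ and $|\beta_m(\infty)|=\sqrt{2/\pi}$, Gronwall's inequality bounds $\beta_m$. The bounds on its derivatives follow from the same identity.

Let $G_t$ be the kernel of $e^{-it\Lambda}\widetilde P_\nu^2$. If $|x|\le c\jb\nu^{-3}|t|$, integration by parts gives $|G_t(x)|\lessapprox\nu^2\jb{\nu t}^{-2}$. The same bound is trivial if $c\jb\nu^{-3}|t|<|x|\le4/\nu$. In the remaining region, use polar coordinates, \eqref{bessel} with $m=0$, and \eqref{vdc}. Altogether,
\begin{equation}\label{Gt}
|G_t(x)|\lessapprox\nu^{1/2}|t|^{-5/6},\qquad|G_t(x)|\lessapprox t^{-2}\quad\text{if }|x|\le c\jb\nu^{-3}|t|.
\end{equation}
For $\nu\le1/4$, the second derivative bound applies in place of \eqref{vdc} and gives $|G_t|\lesssim|t|^{-1}$. The Strichartz estimates in (ii) follow by the usual $TT^*$ argument.

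\emph{Proof of (iii).} Normalize $\|f\|=1$ and let $R_0=4\ell^2/\nu$. By $TT^*$ and \eqref{Gt},
\[
\|L\|^2_{L^2L^\infty(|x|\le R_0)}\le\int\sup_{|x|\le2R_0}|G_t(x)|\,dt\lessapprox\nu^{1/2}R_0^{1/6}+R_0^{-1}\lessapprox(\nu\ell)^{1/3}.
\]
Next consider one angular mode on $R\le|x|\le2R$, where $R\ge R_0$. Up to a constant and angular factors of modulus one, the $TT^*$ kernel is
\[
\int e^{-it\Lambda(r)}J_m(r|x|)J_m(r|x'|)\widetilde P_\nu(r)^2\,r\,dr.
\]
By \eqref{bessel}, this is a sum of integrals as in \eqref{vdc}, with $|a|\le4R$ and
\[
|g|\lesssim R^{-1},\qquad|g'|\lesssim(R\nu)^{-1},\qquad|g''|\lesssim\nu^{-1}.
\]
So the kernel is $\lessapprox R^{-1}|t|^{-1/3}$. For $|t|\ge C\jb\nu^3R$, two integrations by parts bound it by $\lessapprox t^{-2}$. The time integral of its supremum is therefore $\lessapprox R^{-1/3}$. Summing over the modes by Cauchy--Schwarz, we get
\[
\|L\|_{L^2L^\infty(R\le|x|\le2R)}\lessapprox\ell^{1/2}R^{-1/6}\lesssim(\nu\ell)^{1/6}(R_0/R)^{1/6}.
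\]
Summation over $R=2^jR_0$ gives the first estimate. For the second, H\"older's inequality on each region adds a factor $R^{1/24}$. The sum still converges, and $(\nu\ell)^{1/6}R_0^{1/24}\sim\nu^{1/8}\ell^{1/4}$.

\emph{Proof of (iv).} By Plancherel's theorem and Cauchy--Schwarz, the square of the constant is bounded by a multiple of
\begin{equation}\label{measure}
\sup_{\tau,\xi}\int\delta\big(\tau-\Lambda(\xi')-\Lambda(\xi-\xi')\big)\,d\xi',
\end{equation}
where $\xi'$ and $\xi-\xi'$ range over the two spectra. Write $\xi'$ in polar coordinates $(r,\theta)$, with $\theta$ measured from $\xi$. The angle $\theta'$ between $\xi'$ and $\xi-\xi'$ satisfies $|\sin\theta'|\sim|\sin\theta|$. By \eqref{speed}, for small $c_0$ the $r$-derivative of $\Lambda(\xi')+\Lambda(\xi-\xi')$ is at least
\[
V-C\nu^2-(V-c\ul\lambda^2)|\cos\theta'|\gtrsim\ul\lambda^2+\sin^2\theta.
\]
Thus \eqref{measure} is $\lesssim\nu\int(\ul\lambda^2+\sin^2\theta)^{-1}d\theta\lesssim\nu/\ul\lambda$.

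\emph{Proof of (v).} After a finite splitting and a rotation, the spectrum lies in $|\arg\xi|\le1/10$. Divide it into sectors of aperture $J\nu$, with $J\ge1$, and write $L=\sum L_j$ and $f=\sum f^j$ accordingly. The products $L_jL_k$ with $|j-k|\le1$ have boundedly overlapping spectra. By (ii), their sum has $L^2L^2$ norm
\[
\lesssim\Big(\sum_j\|f^j\|^4\Big)^{1/2}\lesssim\nu J^{1/2}\|f\|_*\|f\|_{\rm sec}.
\]
For the sum of the other products, use \eqref{measure}, restricted to pairs of frequencies at angle at least $J\nu$. In the cone under consideration, $\Lambda(\xi')+\Lambda(\xi-\xi')$ is convex in $\xi_2'$. Since $\partial_2\Lambda=V\sin(\arg\xi)+O(\nu^2)$, its $\xi_2'$-derivative has modulus $\gtrsim J\nu$ on these pairs. As $|\xi_1'|\lesssim\nu$, \eqref{measure} is $O(1/J)$. Hence
\[
\nu^{-1}\|L\|_{L^4L^4}^2\lesssim J^{1/2}\|f\|_*\|f\|_{\rm sec}+J^{-1/2}\|f\|_*^2.
\]
Choose $J=\|f\|_*/\|f\|_{\rm sec}$.\qed

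\section{Proof of Lemma \ref{miura}}

After a rescaling, and a time reversal for $a_-$, \eqref{KP} reads
\begin{equation}\label{KPn}
u_t+u_{xxx}+3\partial_x^{-1}u_{yy}+6uu_x=0.
\end{equation}
In this appendix $(\xi,\eta)$ is dual to $(x,y)\in\R^2$. Let
\[
\mathcal Y=\{v\text{ real}:\ v,\ v_x,\ \partial_x^{-1}v_y\in L^2\},\qquad\mathcal M(v)=\partial_x^{-1}v_y-v_x-v^2.
\]
We use the following part of the well-posedness theorem of Kenig and Martel \cite{KM} for the modified KP-II equation. \emph{For $v_0\in\mathcal Y$ there is a global solution $v(t)\in\mathcal Y$ with $\|v(t)\|=\|v_0\|$, such that $\mathcal M(v(t))$ is Bourgain's solution of \eqref{KPn} with datum $\mathcal M(v_0)$.}

Let $\mathcal R=\partial_x(\partial_y-\partial_x^2)^{-1}$ and $u^p(x,y)=u(x-py,y)$. Then
\[
\|\mathcal Ru^p\|^2=\int H_p|\hat u|^2,\qquad H_p=\frac1{\xi^2+(\eta/\xi-p)^2}=\operatorname{Re}\frac1{\xi^2-ip\xi+i\eta}.
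\]
We have to show that $\|\mathcal Ru(t)^p\|^2\lesssim\jb p^{-1}$.

\emph{The Miura variable at $t=0$.} Let $m$ solve $m_y-m_{xx}=u_0^pm$ with $m\to1$ as $y\to-\infty$. By the maximum principle, $e^{-A}\le m\le e^A$, where $A=\|u_0\|_{L^1_yL^\infty_x}$ is independent of $p$. Write $u_0^pm=f^p$, so that $|f|\le e^A|u_0|$ and $m_x=\mathcal Rf^p$. For $\xi,\eta\ne0$,
\[
\int H_p\,d\eta=\pi,\qquad\int H_p\,d\xi=\operatorname{Re}\frac\pi{\sqrt{p^2/4+i\eta}}\le\frac{2\pi}{|p|}.
\]
Minkowski's inequality and Plancherel's theorem in one variable give
\[
\|m_x\|^2\lesssim\min\big(\|f\|_{L^1_yL^2_x}^2,\ |p|^{-1}\|f\|^2_{L^1_xL^2_y}\big)\lesssim\jb p^{-1}.
\]
Also $m_y,m_{xx}\in L^2$, by Plancherel's theorem. The kernel of $\mathcal R$ is $O((|x|+|y|^{1/2})^{-2})$, so it belongs to $L^{3/2,\infty}$. Hence $\mathcal R$ maps $L^2$ to $L^6$ and $L^{6/5}$ to $L^2$. In particular $m_x\in L^4$. It follows that $v_0=m_x/m$ satisfies
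\[
v_0\in\mathcal Y,\qquad\mathcal M(v_0)=u_0^p,\qquad\|v_0\|^2\lesssim\jb p^{-1}.
\]

\emph{The estimate at time $t$.} By Galilean invariance, the solution of \eqref{KPn} with datum $u_0^p$ is, at time $t$, a translate of $u(t)^p$. So $u(t)^p=\mathcal M(v)$ for some $v\in\mathcal Y$ with $\|v\|^2\lesssim\jb p^{-1}$. Thus
\[
v_y-v_{xx}-(v^2)_x=\partial_xu(t)^p.
\]
Multiplying by $v$ and integrating gives $\|v\|_{L^\infty_yL^2_x}+\|v_x\|\lesssim\|u(t)\|=\|u_0\|$. The one-dimensional Gagliardo--Nirenberg inequality then yields $\|v\|_{L^6}\lesssim\|u_0\|$. Finally, $\mathcal Ru(t)^p=v-\mathcal R(v^2)$, and therefore
\[
\|\mathcal Ru(t)^p\|\lesssim\|v\|+\|v\|_{L^{12/5}}^2\le\|v\|+\|v\|^{3/2}\|v\|_{L^6}^{1/2}\lesssim\jb p^{-1/2}.
\]
This proves the lemma.\qed

\end{document}
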